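# The Hilbert scheme of locally Cohen–Macaulay space curves is not connected

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H_{d,g}$ be the Hilbert scheme of locally Cohen–Macaulay curves of degree $d$ and arithmetic genus $g$ in $\mathbb P^3$. We show that $H_{d,g}$ has exponentially many connected components whenever $d$ is large and $g\le cd^2$, for some constant $c>0$. This answers the connectedness question of Martin-Deschamps–Perrin and Hartshorne in the negative, in every characteristic.

## 1. Introduction

We work over an algebraically closed field $\Bbbk$. A *curve* is a closed subscheme of $\mathbb P^3$ of pure dimension one without embedded points. Curves of degree $d$ and arithmetic genus $g$ form an open subscheme $H_{d,g}$ of the Hilbert scheme. The full Hilbert scheme is connected [H2], while its locus of smooth curves need not be. Martin-Deschamps and Perrin [MP] and Hartshorne [H3, H4] asked whether $H_{d,g}$ is always connected.

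The known results were positive. The scheme $H_{d,g}$ is connected for $d\le4$ [N1, NS] and for $g\ge\binom{d-3}{2}-1$ [A, N2, Sa]. The connected component of the extremal curves contains:

- the arithmetically Cohen–Macaulay curves [H3];
- the Koszul curves [P];
- the curves on a smooth quadric [LS];
- all smooth irreducible curves, by Hartshorne, Lella and Schlesinger [HLS].

The last paper also characterizes the irreducible components that meet the extremal component. An irreducible component that misses it was found in [NS], but it lies in the same connected component.

We show that connectedness fails.

**Theorem 1.** *There are constants $c>0$ and $d_0$ such that, for every $d\ge d_0$ and every integer $g\le cd^2$, the scheme $H_{d,g}$ has at least $2^{cd}$ connected components. For fixed $d\ge d_0$, the number of connected components tends to infinity as $g\to-\infty$.*

In particular, for each fixed genus, $H_{d,g}$ is disconnected for all large $d$. The order $d^2$ in the bound on $g$ is optimal by the results above. Our $d_0$ is very large, and we do not try to optimize the constants, which may depend on $\Bbbk$.

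The components we construct are irreducible. All curves in one of them are supported on the same configuration of lines, up to projective equivalence.

**Outline.** Our curves consist of reduced lines, double lines, and fat lines with ideal $\mathcal I_L^k$. The double lines force the configuration to deform as a configuration of lines. We make the configuration rigid, and then the reduced lines prevent the fat lines from deforming. So the family is open.

For closedness we study weighted degenerations, the tool used in [LS, HLS] to produce specializations. If the ratio of the weights is bounded, many fat lines on a quadric force an embedded point. If it is large, three very fat lines do.

The double structures come from Ferrand's construction [F]. The use of incidences to control moduli is in the spirit of von Staudt and Mnëv (see [V]).

**Conventions.** Put $R=\Bbbk[[t]]$ and $K=\Bbbk((t))$. We freely replace $R$ by its normalization in a finite extension of $K$. Besides the classical theory of lines on a smooth cubic surface, we use the following facts.

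- The punctured spectrum of a noetherian local ring of depth at least $2$ is connected [H1].
- If $X$ is flat and of finite type over $R$, then after a finite extension the normalization of $X_{\rm red}$ has generically reduced special fibre [St].
- General translates of subvarieties of a homogeneous space meet in the expected dimension or not at all [K].

## 2. Frames and their curves

Consider a finite set of lines in $\mathbb P^3$, each labelled *plain*, *double*, or *fat of order $k$* for some $k\ge2$. The *degree* of such a line is $1$, $2$ or $\binom{k+1}2$ respectively. Plain and double lines are called *thin*.

For a plain line $\Gamma$, let $\mu(\Gamma)$ be the total degree of the other plain lines and the fat lines that meet it. We call $\Gamma$ an *anchor* if $\mu(\Gamma)=0$.

The set is a **frame** if it satisfies the following conditions.

**(F1)** No three lines pass through a point. Of any two lines that meet, at least one is plain.

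**(F2)** Every plain line $\Gamma$ that is not an anchor has a *clamp*. This consists of three anchors and $2\mu(\Gamma)+3$ double lines, each double line meeting $\Gamma$ and the three anchors.

**(F3)** A fat line $L$ of order $k$ meets exactly $n=2k(k+1)$ lines $\Gamma_1,\dots,\Gamma_n$. The $n$ points
$$(L\cap\Gamma_j,\ \langle L,\Gamma_j\rangle)\in L\times\{\text{planes through }L\}=\mathbb P^1\times\mathbb P^1$$
lie on no curve of bidegree $(2k-1,k)$ and on no curve of bidegree $(2k+1,k-1)$.

A *deformation* of a frame is a lift of its **thin** lines to lines over $R$, such that lifts of meeting lines meet along a section. The frame is *rigid* if every deformation becomes constant after a finite extension of $R$ and a coordinate change congruent to the identity.

For a frame $\Psi$, let $D=D(\Psi)$ be the union of the reduced thin lines and the schemes $V(\mathcal I_L^k)$ for the fat lines. Let $\mathbf a=(a_B)$ be a family of **positive** integers indexed by the double lines. A curve *of type $\mathbf a$* is a subscheme $C\supset D$ with
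$$\mathcal I_D/\mathcal I_C\cong\bigoplus_B\mathcal O_B(a_B).$$
It has no embedded points. Its degree is the total degree of $\Psi$, and its genus is
$$g=p_a(D)-\sum_B(a_B+1).\tag{1}$$

Such curves exist. Indeed, the image of $\mathcal I_D$ in $\mathcal I_B/\mathcal I_B^2=\mathcal O_B(-1)^2$ is a sum of two negative line bundles, so it surjects onto $\mathcal O_B(a_B)$. The surjections from $\mathcal I_D$ form an open subset of a vector space. Hence the $\mathrm{PGL}_4$-translates of the curves of type $\mathbf a$ form an irreducible constructible set
$$\mathcal F(\Psi,\mathbf a)\subset H_{d,g}.$$

**Lemma 2.** *Let $\mathcal C\supset D_R$ be a flat family of curves over $R$ with the same support as $D_R$. If one fibre is of type $\mathbf a$, so is the other.*

*Proof.* The sheaf $\mathcal I_{D_R}/\mathcal I_{\mathcal C}$ is flat, and both its fibres are pure. It is therefore a direct sum of flat sheaves supported on the disjoint lines $B_R$, each of multiplicity one. The fibres of each summand are line bundles of the same degree. ∎

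## 3. Openness

Let $\Delta$ be the reduced union of the plain lines of a frame. Let $W$ be the union of $\Delta$ and the fat schemes $V(\mathcal I_L^k)$.

**Lemma 3.** $\operatorname{Hom}(\mathcal I_W,\mathcal I_\Delta/\mathcal I_W)=0$.

*Proof.* The target is the direct sum of the sheaves $(\mathcal I_\Delta+\mathcal I_L^k)/\mathcal I_L^k$. Fix a fat line $L=\{x=y=0\}$. Let $\mathcal E_i$ be the image of $\mathcal I_\Delta\cap\mathcal I_L^i$ in $\mathcal I_L^i/\mathcal I_L^{i+1}\cong\mathcal O_L(-i)^{i+1}$.

Near $L\cap\Gamma_j$, in coordinates with $\Gamma_j=\{y=z=0\}$, the sheaf $\mathcal E_i$ is generated by $zx^i,x^{i-1}y,\dots,y^i$. Thus $H^0(\mathcal E_i(e))$ is the space of forms of bidegree $(e-i,i)$ vanishing at the $n$ points of (F3). So $\mathcal E_k(3k-1)$ and $\mathcal E_{k-1}(3k)$ have no sections. Both have Euler characteristic $2k(k+1)-n=0$. Therefore
$$\mathcal E_k\cong\mathcal O_L(-3k)^{k+1},\qquad \mathcal E_{k-1}\cong\mathcal O_L(-3k-1)^k.$$

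Let $\varphi$ map $\mathcal I_W$ to the summand belonging to $L$. At the generic point of $L$ we have
$$y\,\varphi(x^{k-i}y^i)=x\,\varphi(x^{k-i-1}y^{i+1})\quad\text{in }\Bbbk(L)[x,y]/(x,y)^k.$$
Let $f_i$ be the homogeneous part of $\varphi(x^{k-i}y^i)$ of a fixed degree less than $k-1$. The $f_i$ satisfy the same relations in the polynomial ring. Then $y^kf_0=x^kf_k$, which forces all $f_i=0$.

By purity, $\varphi$ takes values in $\mathcal E_{k-1}$ and kills $\mathcal I_W\cap\mathcal I_L^{k+1}$. So it factors through a map $\mathcal E_k\to\mathcal E_{k-1}$, and every such map is zero. ∎

**Proposition 4.** *If $\Psi$ is a rigid frame, then $\mathcal F(\Psi,\mathbf a)$ is open in $H_{d,g}$.*

*Proof.* Let $\mathcal C\subset\mathbb P^3_R$ be a flat family whose special fibre $C$ has type $\mathbf a$. Since $\mathcal F(\Psi,\mathbf a)$ is constructible, it suffices to show that the generic fibre belongs to it. Note that $\mathcal C$ is Cohen–Macaulay of dimension two. Extend $R$ so that the normalization of $\mathcal C_{\rm red}$ has generically reduced special fibre.

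*Step 1: double lines persist.* Let $B$ be a double line with generic point $\eta$. We claim that $\mathcal O_{\mathcal C,\eta}$ is not reduced. Suppose it is.

Since $C$ has no embedded points, a section of $\mathcal O_{\mathcal C}[1/t]$ is regular as soon as it is regular at the generic points of $C$. The same holds in completed local rings. Let $\mathcal O'\subset\mathcal O_{\mathcal C}[1/t]$ consist of the sections that are integral at $\eta$ and regular at the other generic points of $C$.

Then $\mathcal O'$ is a finite $\mathcal O_{\mathcal C}$-algebra, flat over $R$, with the same generic fibre as $\mathcal C$. Its special fibre $C'$ has no embedded points, agrees with $C$ away from $B$, and is reduced over $B$.

Let $C^\circ$ be the closure of $C\setminus B$ in $C$. It is smooth at the $\nu$ points where it meets $B$. Hence $C'=B'\cup C^\circ$, where $B'$ is a reduced curve of degree two over $B$.

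The curve $B'$ meets $C^\circ$ over each of these $\nu$ points $P$. Otherwise $\mathcal O'\otimes\widehat{\mathcal O}_{\mathcal C,P}$ would contain an idempotent equal to $1$ on $C^\circ$ and to $0$ on $B'$. This idempotent is regular at both generic points of the special fibre. It would therefore lie in the local ring $\widehat{\mathcal O}_{\mathcal C,P}$, which is absurd.

Since $\chi(\mathcal O_{B'})\le2$, we obtain
$$a_B+2+\chi(\mathcal O_{C^\circ})-\nu=\chi(\mathcal O_C)=\chi(\mathcal O_{C'})\le 2+\chi(\mathcal O_{C^\circ})-\nu .$$
This contradicts $a_B>0$ and proves the claim.

Thus some irreducible component $\mathcal B$ of $\mathcal C$ through $B$ has multiplicity at least two. Since $C$ has multiplicity two along $B$, it is the only component through $B$, and $B$ occurs just once in its special fibre. That fibre is connected and contains no plain line, so it equals $B$ by (F1). Hence $\mathcal B$, with its reduced structure, is a line over $R$.

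*Step 2: $W$ deforms.* Let $\mathcal W$ be the scheme-theoretic closure of $\mathcal C\setminus\bigcup\mathcal B$. Suppose a plain line $\Gamma$ meets a double line $B$ at $P$, and let $u$ be a local parameter on $\Gamma$. The ring $\widehat{\mathcal O}_{\mathcal W,P}$ is finite and torsion-free of rank one over the normal ring $R[[u]]$, so it equals $R[[u]]$. It follows that $\mathcal W$ is a flat deformation of $W$.

By connectedness of the punctured spectrum of $\mathcal C$ at $P$, the schemes $\mathcal W$ and $\mathcal B$ meet in dimension one there. Since $\Gamma\cap B$ is a reduced point, they meet along a section.

*Step 3: plain lines persist.* An anchor is a connected component of $W$, so it lifts to a line in $\mathcal W$.

Let $\Gamma$ be another plain line. The lifts of the three anchors of its clamp lie on a smooth quadric $\{F=0\}$ over $R$. This quadric contains the lifts of the double lines of the clamp, and its special fibre $S$ contains $\Gamma$. No other line of $W$ meeting $\Gamma$ lies on $S$, since it would meet the anchors.

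Suppose $F$ does not vanish on the component of $\mathcal W$ through $\Gamma$. For a suitable $h\geq1$, the restriction $\psi=(F/t^h)|_\Gamma$ is then a nonzero rational section of $\mathcal O_\Gamma(2)$. It is regular wherever $W$ is smooth. By Step 2, it vanishes at the $2\mu(\Gamma)+3$ points where $\Gamma$ meets the double lines of the clamp.

Let $P$ be a point where $\Gamma$ meets another line $\ell$ of $W$, of degree $\mu'$. Choose a function $u$ that is a local parameter on both lines. The ring $\widehat{\mathcal O}_{\mathcal W,P}$ is finite and free over $R[[u]]$. Over $\Bbbk((u))[[t]]$ it splits into two factors, of ranks $1$ and $\mu'$. So the norm of $F$ is
$$t^h\bigl(\psi\cdot(F|_\ell)^{\mu'}+O(t)\bigr).$$
This norm lies in $R[[u]]$, and $F|_\ell$ vanishes to order at most two. Hence $\psi$ has a pole of order at most $2\mu'$ at $P$.

Thus $\psi$ has at least $2\mu(\Gamma)+3$ zeros and at most $2\mu(\Gamma)$ poles, which is impossible in degree two. So the component of $\mathcal W$ through $\Gamma$ lies on $\{F=0\}$. Its special fibre is connected and lies on $S$, so it is $\Gamma$. The component is therefore a line.

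*Step 4.* All thin lines have now been lifted. Their incidences persist, again by connectedness of punctured spectra. By rigidity we may assume that the lifts are constant.

Then $\mathcal I_{\Delta_R}/\mathcal I_{\mathcal W}$ is a flat family of quotients of $\mathcal I_\Delta$. By Lemma 3, the Quot scheme has zero tangent space at the special member. Hence $\mathcal W=W_R$, and Lemma 2 finishes the proof. ∎

## 4. Construction of a family of frames

Call a frame *bipartite* if its plain lines are pairwise disjoint. We will use two further properties.

**(Pin)** Each plain line is one of finitely many common transversals to the double lines it meets.

**(Tie)** For each fat line $L$ and each $j\ge5$, the lines $L,\Gamma_1,\dots,\Gamma_4,\Gamma_j$ of (F3) belong to a double-six on a smooth cubic surface. The eleven lines of this double-six other than $L$ are thin lines of the frame.

We write the two halves of this double-six as
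$$\Gamma_1,\dots,\Gamma_4,\Gamma_j,\Gamma_j'\qquad\text{and}\qquad\Lambda_1,\dots,\Lambda_4,L',L .$$
Here $L$ and $L'$ are the two transversals of $\Gamma_1,\dots,\Gamma_4$, and $L'$ meets $\Gamma_j'$. The line $\Lambda_i$ meets all lines of the first half except $\Gamma_i$.

**Lemma 5.** *If a frame satisfies (Tie), every deformation of it extends to the fat lines, preserving all incidences.*

*Proof.* The lifts of $L',\Gamma_1,\dots,\Gamma_4,\Gamma_j'$ impose at most $4+5\cdot3=19$ conditions on cubics. A cubic containing them contains the lifts of the $\Lambda_i$, and then that of $\Gamma_j$, since these are $4$-secants. Its reduction contains eleven lines of the given smooth cubic, so it equals that cubic.

In a smooth family of cubic surfaces, lines lift and their intersection numbers are constant. Hence $L$ lifts to a transversal of the lifts of $\Gamma_1,\dots,\Gamma_4,\Gamma_j$. This lift is independent of $j$, because the first four lifts have only two transversals and one of them lifts $L'$. ∎

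**Lemma 6.** *For $k\ge2$ and $m\ge1$ there is a bipartite frame satisfying (Pin) and (Tie), called a block, with exactly $m$ fat lines, all of order $k$. It is the disjoint union of the following parts, where $r=r(k)$ and $r'=r'(k)$ do not depend on $m$.*

1. *The **body**: $r+1$ groups of $m$ lines. Each group consists of transversals to three skew lines of the frame, and so lies in one ruling of a smooth quadric $Q_i$, $0\le i\le r$. No line of a group lies on the quadric of another group. The group on $Q_0$ consists of the fat lines.*
2. *Three groups of double lines, each consisting of transversals to three skew lines of the frame.*
3. *$r'$ further thin lines.*

*Proof.* We use two operations on a plain line $\Gamma$.

- To *pin* $\Gamma$, add four general double lines meeting it.
- To *clamp* $\Gamma$, take a general quadric containing it. Add three general lines of the ruling of $\Gamma$ as plain lines, and $2\mu(\Gamma)+3$ general lines of the other ruling as double lines.

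In both cases the new lines meet no old line other than $\Gamma$.

*A cell.* Take a fat line $L$ and $n=2k(k+1)$ general plain lines $\Gamma_j$ meeting it. Then (F3) holds, because general points impose independent conditions on a linear system.

By Schläfli's theorem, each set $L,\Gamma_1,\dots,\Gamma_4,\Gamma_j$ extends to a double-six on a smooth cubic. This holds in every characteristic. Indeed, such sextuples form an irreducible variety of dimension $19$, and every smooth cubic contains one and is determined by it, as in Lemma 5.

Add these double-sixes one at a time, with $\Gamma_j'$ plain and $L',\Lambda_i$ double. No unwanted intersections arise, for the following reasons.

- The line $\Gamma_j$ is a general line meeting $L$.
- The line $\Gamma_j'$ is a general line meeting $L'$, because $\Gamma_j\mapsto\Gamma_j'$ is injective.
- Each $\Lambda_i$ is a general transversal to three of $\Gamma_1,\dots,\Gamma_4$. An older line meeting it lies in the ruling of these three, so it meets both $L$ and $L'$. Such a line is one of $\Gamma_1,\dots,\Gamma_4$.

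Call the last three lines $\Gamma_j$ by the names $E_1,E_2,E_3$. Clamp the other $\Gamma_j$, and then pin all plain lines except the $E_i$. The result is the cell. In it, only $L$ meets all three $E_i$. No further line of the cell lies in the ruling spanned by the $E_i$, since it would meet $L$ and the $\Gamma_j$ are general.

*Translating the cell.* Choose two general transversals $\ell,\ell'$ to the $E_i$. They miss all other lines of the cell. Let $\mathbb G_m$ act on $\mathbb P^3$ with weight $0$ on $\ell$ and weight $1$ on $\ell'$. It preserves each $E_i$. The orbit of any other line $X$ of the cell, together with $\ell$ and $\ell'$, is a ruling of a smooth quadric $Q_X$.

These quadrics are distinct. If $Q_X=Q_Y$ with $X\neq Y$, then in Plücker space the line $\overline{XY}$ meets the chord $\overline{\ell\ell'}$ of the conic of transversals to the $E_i$. As this chord is general, $\overline{XY}$ lies in the plane of the conic. Then both $X$ and $Y$ meet all the $E_i$, a contradiction.

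Take $m$ general $\mathbb G_m$-translates of the cell. They share the $E_i$, and all other lines from different translates are disjoint. These other lines form the body, grouped by the quadrics $Q_X$, with $Q_0=Q_L$.

For each $X\ne L$, add three general lines of the second ruling of $Q_X$. Label them double if $X$ is plain, and plain if $X$ is double. They meet only the translates of $X$. Finally, clamp $E_1,E_2,E_3$ and pin the remaining plain lines. The double lines of these last three clamps form part 2. ∎

### Choice of parameters

We combine seven blocks, with parameters $(k_j,m_j)$, and a *gauge*. The gauge consists of:

- three double lines $Y_1,Y_2,Y_3$ that meet no other line;
- three pinned plain lines in one ruling of a smooth quadric $T$, and five double lines in the other ruling.

Define recursively
$$e_1=88,\qquad k_j=2e_j+14,\qquad s_j=2k_j+4r(k_j),\qquad e_{j+1}=e_j+s_j,$$
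and set $m_7=3$.

The *loose lines* are the lines of the gauge, the lines in part 3 of blocks $1,\dots,6$, and all thin lines of block $7$. Their number $b\geq2$ does not depend on $m_1,\dots,m_6$.

For $j=6,5,\dots,1$ in turn, let $\delta_j$ be the total degree of the loose lines, the fat lines of block $7$, and the bodies of blocks $j+1,\dots,6$. Set
$$m_j=\delta_j+(b+1)s_j+2.\tag{2}$$

Let $o\in M\subset\Pi$ be a flag consisting of a point, a line and a plane. Call it *good* for a body if:

- $o$ lies on none of the $Q_i$;
- $M$ misses the lines of the body and meets $Q_0$ in two distinct points;
- $\Pi$ is not tangent to $Q_0$.

The bad flags form a proper closed subset of the flag variety, which has dimension five. Let $\Phi_0$ be the union of general $\mathrm{PGL}_4$-translates of the seven blocks and the gauge. By Kleiman's theorem it satisfies:

**(Flag)** Every flag is good for the body of at least one of the blocks $1,\dots,6$.

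Consider the reduced variety of all labelled configurations with the same incidences as $\Phi_0$. The frame axioms, (Pin), (Tie), (Flag) and the properties in Lemma 6 all hold in a neighbourhood of $\Phi_0$. For (Flag) this follows from completeness of the flag variety. For (Tie), the cubic in the proof of Lemma 5 always exists and is unique at $\Phi_0$, so it remains smooth nearby.

Fix a nonempty, irreducible, $\mathrm{PGL}_4$-stable **open** subset $\mathcal V$ of this variety on which all these properties hold.

## 5. Making the frame rigid

**Proposition 7.** *There is $c_1>0$ such that for every sufficiently large $d$ there is a rigid frame $\Psi$ of degree $d$ with the following properties.*

1. *It is obtained from some $\Phi\in\mathcal V$ by adding thin lines that lie on a union of four smooth quadrics.*
2. *It has at least $c_1d$ double lines, and $p_a(D(\Psi))\ge c_1d^2$.*

*Proof.* We build a rigid ruler from a closed chain of lines, in the manner of Poncelet, and attach $\Phi$ to it.

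*Step 1: three quadrics.* Write $\mathbb P^3=\mathbb P(\Bbbk^2\oplus\Bbbk^2)$. Let $\ell(X)$ be the graph of a $2\times2$ matrix $X$, and let $\ell_0=\ell(0)$ and $\ell_\infty$ be the two summands. The lines $\ell(X)$ and $\ell(X')$ meet if and only if $\det(X-X')=0$.

For $\gamma\in\Bbbk^*$ with $\gamma^2\ne1$ and $\tau=\gamma+\gamma^{-1}\ne-1$, put
$$A_1=I,\qquad A_2=\begin{pmatrix}\gamma&1\\0&\gamma^{-1}\end{pmatrix},\qquad A_3=\begin{pmatrix}\gamma&0\\2-\tau&\gamma^{-1}\end{pmatrix}.$$
For $i\ne j$, the matrix $A_iA_j^{-1}$ has eigenvalues $\gamma^{\pm1}$. The lines $\ell(\zeta A_i)$ and $\ell_\infty$ form a ruling of a smooth quadric $S_i$. We call the lines of the other ruling *directrices*. They join $[v]\in\ell_0$ to $[A_iv]\in\ell_\infty$.

A finite set of lines is *well placed* if it satisfies three conditions.

- **(W1)** Each line meets $S_1\cup S_2\cup S_3$ in exactly six points, called its *marks*, and no mark lies on two of the lines. Each mark then lies on a unique $\ell(\zeta A_i)$, and we call $\zeta\in\Bbbk^*$ its *level*.
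- **(W2)** The ratio of the levels of two distinct marks is never $\gamma^h$ with $|h|\le10$.
- **(W3)** The directrices through two distinct marks are disjoint.

A general translate of any finite set of lines is well placed. Indeed, the pairs of points violating (W2) or (W3) form a set of dimension at most three, so a general line contains no such pair. The points conflicting with the marks of one line lie on a curve. A general second line, whether skew to the first or meeting it, misses that curve.

For $\Phi\in\mathcal V$, let $Z$ be a line in the ruling of $T$ that contains the three plain lines. Call $Z$ *admissible* if $Z\notin\Phi$, if $Z$ meets no line of $\Phi$ except the five double lines on $T$, and if $\Phi\cup\{Z\}$ is well placed.

On a dense open set of pairs $(\gamma,\Phi)$, an admissible line exists and $T$ shares no line with any $S_i$. Choose an irreducible étale cover $\mathcal U$ of this open set on which the levels of the marks of $\Phi$ are regular functions.

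*Step 2: choosing $\Phi$.* For each $i$, *reserve* one mark of $Y_i$ on $S_i$. We claim that $\gamma$ and the levels of the unreserved marks of the double lines determine $\Phi$ up to finitely many choices.

The levels of $\ell(X)$ on $S_i$ are the eigenvalues of $XA_i^{-1}$. So any five levels determine $\det X$ and the three traces $\operatorname{tr}(XA_i^{-1})$. The traces confine $X$ to an affine line with direction
$$\begin{pmatrix}1&(\gamma-\gamma^{-1})/(\tau-2)\\ \gamma^{-1}-\gamma&-1\end{pmatrix}.$$
This matrix has determinant $\tau+1\ne0$, so $\det X$ leaves at most two choices of $X$. The plain lines are then determined up to finitely many choices by (Pin), and the fat lines by (Tie). This proves the claim.

We can therefore *select* unreserved marks on double lines whose levels $\zeta_1,\dots,\zeta_l$, together with $\gamma$, form a transcendence basis of $\Bbbk(\mathcal U)$. After shrinking $\mathcal U$, the map
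$$(\gamma,\zeta_1,\dots,\zeta_l):\mathcal U\to\mathbb G_m^{l+1}\tag{3}$$
is dominant and quasi-finite.

Let $N$ be large and invertible in $\Bbbk$, and let $\gamma$ be a primitive $N$-th root of unity. A fixed nonzero polynomial cannot vanish on all of $\{\gamma\}\times\langle\gamma\rangle^l$ when $N$ is large. So we can fix a point of $\mathcal U$ over this $\gamma$ at which all selected levels are powers of $\gamma$. This gives $\Phi$.

*Step 3: the frame $\Psi$.* The number of inadmissible lines $Z$ is finite at each point of $\mathcal U$, and hence bounded on $\mathcal U$.

For an admissible $Z$, the number of admissible $Z'$ such that $\{Z,Z'\}$ is not well placed is also bounded. Indeed, such a $Z'$ meets one of a bounded number of lines on the $S_i$, and each of these meets $T$ at most twice.

At least $N/2-O(1)$ admissible lines have a mark on $S_1$ with level in $\langle\gamma\rangle$. A greedy choice among them gives $\nu=\lfloor\varepsilon N\rfloor$ lines $Z_1,\dots,Z_\nu$ such that $\Phi\cup\{Z_1,\dots,Z_\nu\}$ is well placed. Here $0<\varepsilon\le10^{-4}$ is independent of $N$. On each $Z_j$, *select* such a mark.

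Let $\Psi$ consist of $\Phi$ and the following lines.

- The plain lines $Z_1,\dots,Z_\nu$.
- For each $Z_j$, the directrix through one of its unselected marks, as a double line. Choose thirteen of these directrices on $S_2$, thirteen on $S_3$, and the rest on $S_1$.
- The plain lines $\ell_0,\ell_\infty,\ell_1,\ell_2,\ell_3$, where for $i=1,2,3$ the line $\ell_i$ is the $\ell(\zeta A_i)$ through the reserved mark of $Y_i$.
- The plain *ruler lines* $\rho_{i,h}=\ell(\gamma^hA_i)$, for $h\in\mathbb Z/N$. We omit those that pass through an unselected mark or meet one of $\ell_1,\ell_2,\ell_3$.

We may also omit further ruler lines, provided their levels are separated as in (W2) from each other and from those of all marks. By (W2), no ruler line through a selected mark is omitted.

Conditions (W1)–(W3) show that the new intersections are exactly the following.

- Each $Z_j$ meets the five double lines on $T$.
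- A directrix on $S_i$ meets its own $Z_j$, the lines $\ell_0,\ell_\infty,\ell_i$, and the ruler lines on $S_i$.
- The line $\ell_i$ meets $Y_i$.
- A ruler line passes through each selected mark.
- The line $\rho_{i,h}$ meets $\rho_{j,h\pm1}$ for $j\ne i$, when both are present.

These intersections occur at distinct points, so (F1) holds. The plain and fat lines of $\Phi$ acquire no new intersections. A ruler line on $S_i$ has $\mu\le5$ and is clamped by $\ell_0,\ell_\infty,\ell_i$ and thirteen directrices. Each $Z_j$ has $\mu=1$ and is clamped by the gauge lines on $T$. So $\Psi$ is a frame.

*Step 4: rigidity.* Consider the incidence graph of the ruler lines. Each omission removes one vertex, or one vertex and its four neighbours, and the omissions are far apart. Hence the graph is connected. It also has a closed path of length $N$ along which $h$ increases by one at each step. For example, one passes an omission centred at $\rho_{1,0}$ by the path
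$$\rho_{2,-2},\ \rho_{1,-1},\ \rho_{2,0},\ \rho_{1,1},\ \rho_{2,2}.$$

Take a deformation of $\Psi$, and change coordinates so that $\ell_0$ and $\ell_\infty$ are constant. Three lifted directrices of $S_i$ determine a projectivity $\ell_0\to\ell_\infty$. After extending $R$, represent it by $A_i'\in\mathrm{SL}_2(R)$ lifting $A_i$. The lift of $\rho_{i,h}$ is then $\ell(x_{i,h}A_i')$, where $x_{i,h}$ lifts $\gamma^h$.

Let $\lambda_{ij}=\lambda_{ji}$ be the eigenvalue of $A_i'A_j'^{-1}$ that lifts $\gamma$. The incidences give
$$x_{j,h+1}=\lambda_{ij}\,x_{i,h}.$$
Comparing the two paths from $\rho_{i,h}$ to $\rho_{i,h+2}$, away from the omissions, shows that the $\lambda_{ij}$ have equal squares. They also have equal reductions, so they are all equal to one element $\lambda$. The closed path gives $\lambda^N=1$, so $\lambda=\gamma$. By connectedness $x_{i,h}=x\gamma^h$, and rescaling one summand makes $x=1$.

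We can also arrange $A_1'=I$. Take as a basis a $\gamma$-eigenvector of $A_2'$ and a $\gamma^{-1}$-eigenvector of $A_3'$, scaled so that $A_2'=A_2$. The equation $\operatorname{tr}(A_2'A_3'^{-1})=\tau$ then gives $A_3'=A_3$. So all ruler lines are constant.

By Lemma 5, the deformation defines an $R$-point of $\mathcal V$. With $\gamma$ constant, it lifts to an $R$-point of $\mathcal U$. The selected marks lie on constant ruler lines, so this point lies in a fibre of (3). It is therefore constant.

Finally, the $Z_j$, then the directrices, and then the $\ell_i$ are constant. Indeed, each lies in a constant ruling and meets a constant line not contained in the quadric. Thus $\Psi$ is rigid.

*Step 5: degree and genus.* For large $N$ there are at most $N/1000$ marks. Without the optional omissions, the degree of $\Psi$ is within $N/500$ of $3N$. We can make any number of optional omissions up to $N/25$. So every integer in $[2.97N,\,2.99N]$ occurs as a degree. These intervals cover all large integers.

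There are at least $\nu-26$ directrices and at least $N/2$ ruler lines on $S_1$. By (F1), $\chi(\mathcal O_D)$ is the sum of the Euler characteristics of the components minus the lengths of their intersections. Hence
$$p_a(D)\ge(\nu-26)N/2-O(N).$$
All added lines lie on $S_1\cup S_2\cup S_3\cup T$. This proves the proposition. ∎

## 6. Closedness

**Proposition 8.** *If $\Psi$ is as in Proposition 7, then $\mathcal F(\Psi,\mathbf a)$ is closed in $H_{d,g}$.*

*Proof.* Let $C_0\in H_{d,g}$ lie in the closure. Then $C_0$ is the flat limit of $\sigma C$, for some curve $C\subset\mathbb P^3_K$ of type $\mathbf a$ and some $\sigma\in\mathrm{PGL}_4(K)$.

Equivalently, $\mathbb P^3_K$ has two models over $R$. In the *old* model the frame is constant. In the *new* model the closure $\mathcal C$ of $C$ has special fibre $C_0$. We say *reduction* for the old model and *limit* for the new one.

By the theory of elementary divisors, there are old coordinates $x,y,z,w$ over $R$ such that
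$$x'=t^\alpha x,\qquad y'=t^\beta y,\qquad z'=z,\qquad w'=t^{-\kappa}w$$
are new coordinates, with $\alpha\ge\beta\ge0$ and $\kappa\ge0$. Adding $\Bbbk$-linear combinations of $x',y'$ to $z'$ and $w'$ preserves this form. So we may assume that the limit $M_0$ of the line $M=\{z=w=0\}$ misses $C_0$. Put
$$o=(1:0:0:0),\qquad\Pi=\{w=0\},\qquad p=\alpha+\kappa,\qquad q=\beta+\kappa.$$

If $p=0$, the two models agree, and $C_0\in\mathcal F(\Psi,\mathbf a)$ by Lemma 2. We show that $p>0$ is impossible, using two observations.

**(A)** Projection from $M$ is a finite map from the Cohen–Macaulay surface $\mathcal C$ to $\mathbb P^1_R$, so it is flat. Thus, if a plane $H\supset M$ has limit $H_0$, then $C\cap H$ has limit $C_0\cap H_0$. Moreover, the schemes $C_0\cap H_0$ form a flat family as $H_0$ varies in the pencil through $M_0$.

**(B)** Let $1\le j\le7$. Consider the part of $C$ supported on $\Psi\setminus\Phi$, on part 2 of blocks $1,\dots,6$, and on the bodies of blocks $1,\dots,j-1$. It lies on a surface of degree $e_j$ that contains no plane. Indeed, the first two sets of lines lie on $4+18$ smooth quadrics, whose squares have total degree $88$. The body of block $i$ lies on the surface $Q_0^{k_i}Q_1^2\cdots Q_r^2$, of degree $s_i$.

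We also use that the limit ideal of a union contains the product of the limit ideals of its parts.

### Case 1: $0<p\le bq$

Here $p\ge q>0$. By (Flag), the reduction of $(o,M,\Pi)$ is good for the body of some block $j\le6$. Write $k,m,s,e,\delta$ for $k_j,m_j,s_j,e_j,\delta_j$.

For $u\in R$, let $H_u=\{z=uw\}$. Setting $w=1$, the old affine coordinates on $H_u\setminus M$ are $x,y$. The new ones are $X=t^px$ and $Y=t^qy$. Let $J_u\subset\Bbbk[X,Y]$ be the ideal of the limit of $C\cap H_u$.

*A special plane.* The line $M$ meets $Q_0$ in two sections over $R$. Through one of them passes a line $\rho\subset Q_0$ that meets all $m$ fat lines of the body. The plane $\langle M,\rho\rangle$ is tangent to $Q_0$, so its reduction differs from that of $\Pi$. It is therefore $H_{u_0}$ for some $u_0\in R$.

In this plane, $C$ contains $m$ fat points of order $k$ on $\rho$. Their old coordinates lie in $R$, so in the new model they all tend to the origin. Let $f=0$ be the limit of $\rho$, and let $l$ be a linear form in $X,Y$ independent of $f$. The ideal of the fat points is the $k$-th power of a complete intersection with limit $(f,l^m)$. Hence
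$$J_{u_0}\subset(f,l^m)^k.\tag{4}$$

*A general plane.* Let $u\in\Bbbk$ be general. In the reduction, $H_u$ cuts each $Q_i$ in a smooth conic. It cuts each line of the body in a point outside $M$ that lies on just one of these conics.

Thicken the corresponding sections of the old affine plane over $R$, to order $k$ on $Q_0$ and to order $2$ on the other quadrics. Their union $\mathcal Z$ is finite and flat over $R$. Its generic fibre contains the body's part of $C\cap H_u$.

Consider $m$ points of even order $\omega$ on a smooth conic. Polynomials of degree at most $\omega m/2+2\omega$ surject onto their coordinate ring. To see this, filter the ring by powers of the equation of the conic. The $i$-th graded piece is a divisor of degree $(\omega-i)m$ on the conic, onto which polynomials of degree $\omega m/2$ surject.

Now let $F=(Q_0^kQ_1^2\cdots Q_r^2)|_{H_u}$, of degree $s$. Multiplying by the factors of $F$ that belong to the other conics isolates each group of points. By Nakayama's lemma, $\mathcal O_{\mathcal Z}$ is therefore spanned over $R$ by the monomials of degree at most $km/2+s$.

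The polynomial $F$ vanishes on $\mathcal Z$. Its coefficient of $x^s$ is a unit, because the reduction of $o$ lies on no $Q_i$. Dividing by $F$, we need only those spanning monomials whose degree in $x$ is less than $s$.

Give $x,y$ the weights $p,q$. Since $p\le bq$, these spanning monomials have weight at most $q(km/2+s+bs)$. Put
$$n_1=km/2+(b+1)s+1.$$
Every monomial of degree $n_1$ is congruent on $\mathcal Z$ to an $R$-linear combination of monomials of smaller weight. So the limit ideal of $\mathcal Z_K$ contains $(X,Y)^{n_1}$, and in particular $l^{n_1}$.

By (B), the limit ideal of the part described there contains a nonzero polynomial $G$ of degree at most $e$. The remaining part of $C\cap H_u$ has length $\delta$, and its limit ideal multiplies $Gl^{n_1}$ into $J_u$. Thus $J=J_u$ satisfies the following condition:
$$\text{there is }G\ne0\text{ with }\deg G\le e\text{ and }\dim_\Bbbk\bigl(Gl^{n_1}\cdot\Bbbk[X,Y]/J\bigr)\le\delta.\tag{5}$$

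*Comparison.* Condition (5) is closed in flat families, since it is a rank condition with $G$ ranging over a projective space. The new equation of $H_u$ is $z'=t^\kappa uw'$. By (A), the ideal $J_u$ is independent of $u$ if $\kappa>0$, and it varies in a flat family with $u\bmod t$ if $\kappa=0$. In either case (5) holds for $J_{u_0}$. By (4) it then holds for $(f,l^m)^k$.

Write $G=f^iG_1$ with $f\nmid G_1$, and let $i'$ be the order at the origin of $G_1|_{f=0}$. Then $i+i'\le e$. The $i$-th graded piece of $\Bbbk[f,l]/(f,l^m)^k$ for the $f$-adic filtration is $\Bbbk[l]/(l^{m(k-i)})$. So the dimension in (5) is at least
$$m(k-i)-i'-n_1\ \ge\ m(k-e)-n_1\ =\ 7m-(b+1)s-1.$$
By (2) this exceeds $\delta$, a contradiction.

### Case 2: $p>bq$

Put $k=k_7$. In the new coordinates, every line of $\Psi$ is a graph
$$x'=\xi(z',w'),\qquad y'=\eta(z',w'),$$
where $\xi,\eta$ are linear forms over $R$. Let $v$ denote the minimum valuation of the coefficients of a form.

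Suppose the reduction of a line misses that of $o$. Then on this line $x$ is an $R$-linear combination of $y,z,w$, so
$$v(\xi)\ge\alpha-\beta=p-q.\tag{6}$$
For two such lines that are skew in the frame, we have
$$v(\eta_1-\eta_2)\le q.\tag{7}$$
Indeed, the planes joining them to $o$ have equations $y-t^{-\beta}\eta_i(z,t^{-\kappa}w)=0$. If (7) failed, these equations would differ by an element of $tR[z,w]$. The two planes would then have the same reduction, and the reductions of the lines would be coplanar.

*Claim: for every plane $H_0\supset M_0$, the scheme $C_0\cap H_0$ lies on a plane curve of degree $2k-1$.*

By (A) and semicontinuity, it suffices to treat $H=\{z'=uw'\}$ for general $u\in\Bbbk$. Set $w'=1$.

The plain loose lines are pairwise skew, and so are the double loose lines. In each class, set aside the line, if there is one, whose reduction passes through that of $o$. The remaining lines of the class cut $H$ in at most $b$ points $(x_i',y_i')$, with $v(x_i')\ge p-q$ and $v(y_i'-y_h')\le q$. The interpolation polynomial
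$$\phi(y')=\sum_i x_i'\prod_{h\ne i}\frac{y'-y_h'}{y_i'-y_h'}$$
has coefficients of valuation at least $p-bq>0$. So $x'-\phi(y')$ vanishes at these points and has limit $x'$. Squaring for the double lines, we find that $x'^3$ vanishes on the limit of this part of $C\cap H$.

The other parts are handled as follows.

- The lines set aside contribute a scheme lying on a cubic.
- The three fat points of block $7$ lie on a curve of degree $3k/2$, namely $k/2$ times the sum of the three lines joining them in pairs.
- Everything else lies on a curve of degree $e_7$, by (B).

The total degree is $6+3k/2+e_7=2k-1$. This proves the claim.

At least two of the three fat lines of block $7$ have reductions that miss the reduction of $o$. Let $\xi,\eta$ be the differences of their defining forms. By (6), (7) and $b\ge2$, we have $v(\xi)>v(\eta)$. So the planes
$$\{\eta(z',w')=\lambda\,\xi(z',w')\},\qquad\lambda\in\Bbbk,$$
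all have the same limit $H_0$.

In the plane with parameter $\lambda$, the line joining the two fat points passes through $(x':y':z':w')=(1:\lambda:0:0)$. It meets $C$ in length at least $2k$. Its limit is a line of $H_0$ through the same point, meeting $C_0$ in length at least $2k$. This limit is not $M_0$, because $M_0$ misses $C_0$.

We obtain infinitely many distinct such lines. By Bézout's theorem, each is a component of the curve of degree $2k-1$ given by the claim. This is a contradiction. ∎

## 7. Proof of Theorem 1

Let $d$ be large and let $\Psi$ be the frame of Proposition 7. Let $\theta$ be its number of double lines, so that $c_1d\le\theta\le d$. By Propositions 4 and 8, each $\mathcal F(\Psi,\mathbf a)$ is open and closed. Being irreducible, it is a connected component.

The multiset $\{a_B\}$ can be read off from any curve in this component. The double lines are the components of multiplicity exactly two, and $\mathcal O_B(a_B)$ is the sheaf of nilpotent functions supported on $B$.

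Let $g\le c_1d^2/2$. By (1), the number of connected components of $H_{d,g}$ is at least the number of partitions of
$$n=p_a(D)-g-\theta\ \ge\ c_1d^2/2-d$$
into exactly $\theta$ positive parts. For fixed $d$, this number tends to infinity as $g\to-\infty$.

Finally, let $h=\lceil cd\rceil$, with $0<c\le c_1/2$ small. Choose any subset of $\{2,\dots,h+1\}$, add parts equal to $1$ until there are $\theta-1$ parts, and add a last part that brings the sum to $n$. If $c$ is small enough and $d$ is large, the last part exceeds $h+1$. Different subsets then give different partitions, so there are at least $2^h\ge2^{cd}$ of them. ∎
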